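\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Higher normality in small codimension]{Higher normality and equations of smooth subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

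\begin{abstract}
Let $X\subset\PP^n$ be a smooth complex variety of dimension $d$ and codimension $c$. We show that there is a constant $C$, depending only on $c$, such that $X$ is $k$-normal for all $k\le d-C$, and the minimal equations of $X$ of degree at most $d-C$ define a complete intersection which is smooth along $X$. In each codimension $c\ge3$ this proves Zak's conjecture on $k$-normality in all but finitely many dimensions, with a range about $c-1$ times the conjectured one. For $d\ge C$ we deduce Hartshorne's conjecture for varieties defined in degrees at most $d-C$, for varieties with canonical bundle $\cO_X(e)$ where $e\le d-C$, and for arithmetically Buchsbaum varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations and the deficiency modules of a projective subscheme can be read off from suitable resolutions of its ideal sheaf. For arithmetically Buchsbaum subschemes these are the $\Omega$-resolutions of Chang \cite{Ch} and Nagel \cite{Na}. In codimension two Chang decided which of them belong to smooth varieties. In higher codimension Nagel bounded the possible twists and left the question of smoothness open \cite[Proposition 5.14 and Remark 5.19]{Na}. Behind this question stands Hartshorne's conjecture \cite{Ha}, which predicts that a smooth variety whose dimension exceeds twice its codimension is resolved by a Koszul complex. In this paper we show that the equations and the first deficiency module are as predicted in all degrees up to the dimension minus a constant.

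Let $X\subset\PP^n$ be a smooth irreducible complex variety of dimension $d$ and codimension $c\ge2$, with ideal sheaf $\cJ_X$ and homogeneous ideal $I(X)$. It is called {\it $k$-normal} if $H^1(\cJ_X(k))=0$. Zak's theorem on linear normality \cite{Za} says that $X$ is $1$-normal if $d>2(c-1)$. Zak has conjectured (cf.\ \cite{DM}) that $H^i(\cJ_X(k))=0$ whenever $i\ge1$, $k\ge0$ and $d>(i+k)(c-1)$. The case $i=1$ is his conjecture on $k$-normality:
\begin{equation}\label{zak}
d>(k+1)(c-1)\quad\Longrightarrow\quad X\text{ is $k$-normal.}
\end{equation}
Quadratic normality was studied by Peternell, Le Potier and Schneider \cite{PLS}. In codimension two Alzati and Ottaviani \cite{AO} obtained a bound which is linear in $k$. In arbitrary codimension Brandigi \cite{Br}, extending a method of Ran, obtained a bound which is quadratic in $k$, assuming that the $(k+1)$-secant lines fill $\PP^n$. In our main result $k$ is no longer multiplied by the codimension.

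\begin{theorem}\label{main}
For every $c$ there is a constant $C=C(c)$ with the following property. Let $X\subset\PP^n$ be smooth of codimension $c$ and dimension $d$, and let $1\le k\le d-C$. Then:
\begin{itemize}
\item[(a)] $X$ is $k$-normal.
\item[(b)] The minimal generators of $I(X)$ of degree at most $k$ form a regular sequence, and the complete intersection they define is smooth along $X$.
\end{itemize}
\end{theorem}

If $c\ge3$, the hypothesis of \eqref{zak} implies $k<d/2$. Hence we obtain:

\begin{corollary}
Zak's conjecture \eqref{zak} is true for all $k$ if $c\ge3$ and $d\ge2C(c)$.
\end{corollary}

The method also settles several cases of Hartshorne's conjecture. For $d\ge3c$, Barth's theorem allows us to write the total Chern class of the normal bundle as $\prod_{i=1}^c(1+\alpha_ih)$, where $h$ is the hyperplane class and $\alpha_i\in\CC$. We call the $\alpha_i$ the {\it roots} of $X$. For a complete intersection they are the degrees of the equations.

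\begin{theorem}\label{ci}
The constant $C$ can be chosen so that $X$ is a complete intersection whenever $d\ge C$ and one of the following conditions holds:
\begin{itemize}
\item[(a)] $X$ is an irreducible component of the common zero set of forms of degree at most $d-C$.
\item[(b)] All roots of $X$ have real part at most $d-C$.
\item[(c)] $\omega_X\cong\cO_X(e)$ with $e\le d-C$.
\item[(d)] $X$ is arithmetically Buchsbaum.
\end{itemize}
\end{theorem}

Part (a) should be compared with the theorem of Bertram, Ein and Lazarsfeld \cite{BEL}, which requires equations of degree at most $n/(2c)$. Up to the value of the constant, Theorem \ref{main}(b) and parts (c) and (d) of Theorem \ref{ci} extend to every codimension the codimension two results of Ran \cite{Ra}, Holme and Schneider \cite{HS} and Chang \cite{Ch}, respectively. For criteria in terms of the degree of $X$ we refer to Erman, Sam and Snowden \cite{ESS}, and to Fedorov \cite{Fe}, who treats $\deg X<d$.

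Our argument does not give an explicit value of $C$. It leaves \eqref{zak} open in finitely many dimensions for each $c\ge3$, and for $c=2$ it misses \eqref{zak} by an additive constant. We do not prove the part of Zak's conjecture which concerns $i\ge2$.

The idea of the proof is to invert $h$ in the twisted Hodge cohomology of $X$. The Atiyah class of the conormal bundle then becomes an operator whose eigenvalues are the roots, and its eigenspaces for small eigenvalues satisfy a K\"unneth formula. A failure of $k$-normality would produce a class of odd degree all of whose antisymmetric tensor powers are non-zero. This is impossible for a bundle of rank $c$. To invert the nilpotent class $h$ we let $d$ tend to infinity along an ultrafilter. Ultraproducts were applied to Hartshorne's conjecture, in a different way, in \cite{ESS}. The device of enlarging a complete intersection which is smooth along $X$ by one equation at a time also occurs in \cite{Fe}.

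Section 2 collects facts on roots, Atiyah classes and Schur functors. In Section 3 we resolve the truncated cohomology complex of $X$ and show that its small twists are sums of roots. Stable cohomology is introduced in Section 4, and the K\"unneth formula is proved in Section 5. Section 6 contains the proof of Theorem \ref{main}. In the final section we derive Theorem \ref{ci}.

\section{Preliminaries}

Throughout, $R=\CC[x_0,\ldots,x_n]$ has irrelevant ideal $\fm$, and $\PP=\PP^n$. We write $N$ for the normal bundle of $X$ and $\Omega^p=\Omega^p_X$. For complexes of graded modules, {\it degree} means cohomological degree and {\it weight} means internal degree. Tensor products and pull-backs of complexes of sheaves are derived. We always assume
$$
d\ge\max\{3c,\ c(c+1)/2,\ 2^c+2\}.
$$
By the theorems of Barth and Larsen (cf.\ \cite[Section 3.2]{La}), the restriction $H^i(\PP,\CC)\to H^i(X,\CC)$ is bijective for $i\le d-c$, and $\operatorname{Pic}X$ is generated by $\cO_X(1)$. The Kodaira--Akizuki--Nakano theorem gives $H^q(\Omega^p(w))=0$ if $w<0$ and $p+q<d$.

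\begin{lemma}\label{positive}
Every root of $X$ has positive real part.
\end{lemma}

\begin{proof}
Write $c_i(N)=\gamma_ih^i$. By the Routh--Hurwitz criterion, the zeros of $\sum\gamma_ix^{c-i}=\prod(x+\alpha_i)$ lie in the open left half-plane if the determinants $\det(\gamma_{2i-j})_{1\le i,j\le l}$ are positive for $l\le c$. Reversing the order of rows and columns, we see that the $l$-th determinant is the coefficient of $h^{l(l+1)/2}$ in the Schur polynomial $\det(c_{\lambda_i-i+j}(N))$ for $\lambda=(l,l-1,\ldots,1)$. The bundle $N$ is ample. Hence this polynomial has positive degree on a linear section of dimension $l(l+1)/2$, by the theorem of Fulton and Lazarsfeld \cite{FL}.
\end{proof}

Every $E\in D^b(X)$ has an Atiyah class $\operatorname{at}_E\colon E\to E\otimes\Omega^1[1]$ (cf.\ \cite{At} and \cite[Section 10.1]{HL}). It is natural in $E$, commutes with shifts, and satisfies $\operatorname{at}_{E\otimes E'}=\operatorname{at}_E\otimes1+1\otimes\operatorname{at}_{E'}$. We normalize it by $\operatorname{at}_{\cO(1)}=h$.

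\begin{lemma}\label{CH}
Let $E$ be a vector bundle of rank $r$ on $X$. Then:
\begin{itemize}
\item[(a)] The map $H^q(E\otimes\Omega^p)\to H^{q+1}(E\otimes\Omega^{p+1})$ induced by $\operatorname{at}_E$ is zero.
\item[(b)] $\sum_i(-1)^ic_i(E)\operatorname{at}_E^{r-i}=0$ in $H^r(\mathcal{E}nd\,E\otimes\Omega^r)$.
\item[(c)] The class $c_r(E)$ annihilates all groups $H^q(E\otimes\Omega^p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nabla'+\bar\partial$ be a Chern connection. Up to a constant factor, $\operatorname{at}_E$ is represented by its curvature $\Theta=\bar\partial\nabla'+\nabla'\bar\partial$. If $\bar\partial x=0$, then $\Theta x=\bar\partial\nabla'x$. This gives (a). Claim (b) is the Cayley--Hamilton theorem for $\Theta$ over the commutative ring of forms of even degree. Claim (c) follows from (a) and (b).
\end{proof}

Let $\iota\colon X\to\PP$ be the inclusion, and put $\cG=\iota^*\iota_*\cO_X$. The cohomology sheaf of $\cG$ in degree $-i$ is $\Lambda^iN^*$. Locally $\cG$ is the restriction of a Koszul complex, so it has zero differential there.

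Put $s=2^{c-1}+1$. Let $\varepsilon$ be the central idempotent in the group algebra of the symmetric group on $s^2$ letters which belongs to the square partition $(s,\ldots,s)$. Permutations always act on tensor powers with the Koszul sign rule. For a graded vector space $W$ we have by \cite[Corollaire 1.9]{De}
\begin{equation}\label{schur}
\varepsilon\cdot W^{\otimes s^2}=0\iff\dim W^{\rm even}<s\ \text{ and }\ \dim W^{\rm odd}<s.
\end{equation}
Hence the direct summands cut out by $\varepsilon$ in the $s^2$-th tensor powers of $\cG$, of $\iota^*\cJ_X$, and of their shifts and twists are locally acyclic. Thus they are zero.

\section{The truncated cohomology complex}

The free resolution of $X$ may be very long. In this section we replace it by a free complex which extends only $c$ steps to the left, and we restrict its twists.

Let $B=\tau_{<d}R\Gamma_*(\cO_X)$ be the canonical truncation of the \v Cech complex of $\bigoplus_w\cO_X(w)$. It is a complex of graded $R/I(X)$-modules with sheafification $\cO_X$. Its cohomology consists of the finitely generated modules $H^j_*(\cO_X)$, $0\le j<d$. Let $G\to B$ be its minimal free resolution over $R$. Thus
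$$
G^j=\bigoplus_wT^j_w\otimes R(-w),\qquad T^j_w=H^j(B\otimes^L_R\CC)_w .
$$
The full \v Cech complex has no local cohomology at $\fm$. Hence $R\Gamma_\fm(B)$ is concentrated in degree $d+1$, and the Auslander--Buchsbaum formula for complexes gives
\begin{equation}\label{left}
G^j=0\quad\text{if }j<-c.
\end{equation}

\begin{definition}
We put
$$
\rho(X)=\inf\{a+w\mid H^a(\cO_X(w))\ne0,\ \ d-2^c-1\le a\le d-1\},
$$
where the infimum of the empty set is $\infty$.
\end{definition}

Kodaira's theorem shows that
\begin{equation}\label{rho}
\rho(X)\ge d-2^c-1.
\end{equation}

\begin{proposition}\label{sums}
Suppose that $T^j_w\ne0$, where $j\le d-2^c-1$ and $j+w<\rho(X)$. Then $w=\sum_{l\in I}\alpha_l$ for some subset $I\subset\{1,\ldots,c\}$.
\end{proposition}

\begin{proof}
Let $K_{\le p}$ be the part in degrees $-p,\ldots,0$ of the Koszul complex on $x_0,\ldots,x_n$. Its sheafification is $\Omega_\PP^p[p]$, and the inclusion $K_{\le p}\subset K_{\le p+1}$ becomes multiplication by $h$, up to a non-zero factor. Put $H_p=H^j(K_{\le p}\otimes_RB)_w$. Then $H_{n+1}=T^j_w$, and
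$$
H_p=H^{j+p}(X,\Omega^p_\PP|_X(w))\quad\text{if }j+p<d.
$$
There are exact sequences
$$
\Lambda^{p+1}R_1\otimes H^{j+p}(B)_{w-p-1}\to H_p\to H_{p+1}\to\Lambda^{p+1}R_1\otimes H^{j+p+1}(B)_{w-p-1}.
$$
Since $j+w<\rho(X)$, the outer terms vanish for $p\ge p_0=d-2^c-1-j$. Hence $H_{p_0}\ne0$, and multiplication by $h^{2^c}$ is injective on $H_{p_0}$.

On the other hand, the exterior algebra of $\Omega^1_\PP|_X$ is filtered by the powers of the ideal generated by $N^*$. The quotients of the induced filtration of $\Omega^p_\PP|_X$ are $\Lambda^iN^*\otimes\Omega^{p-i}$, $0\le i\le c$. The top Chern class of $(\Lambda^iN^*)(w)$ is
$$
\prod_{|I|=i}\Bigl(w-\sum_{l\in I}\alpha_l\Bigr)\,h^{\binom ci}.
$$
Suppose $w$ is none of these sums. Then Lemma \ref{CH}(c) shows that $h^{\binom ci}$ maps a cohomology class coming from the $i$-th step of the filtration to a class coming from the next step. Thus $h^{2^c}$ annihilates $H_{p_0}$, a contradiction.
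\end{proof}

\section{Stable cohomology}\label{stable}

We now fix $c$, a sequence of smooth varieties $X_\nu\subset\PP^{n_\nu}$ of codimension $c$, and integers $t_\nu\ge1$, such that
\begin{equation}\label{setting}
d_\nu\to\infty\quad\text{and}\quad\rho(X_\nu)-t_\nu\to\infty .
\end{equation}
We also fix a non-principal ultrafilter on the set of indices. ``Almost all'' refers to this ultrafilter.

The index $\nu$ will be suppressed. Thus sheaves, maps and numbers are sequences, and an assertion about them is meant for almost all $\nu$. A {\it constant} is a number independent of $\nu$. The ultraproduct of a sequence $W$ of vector spaces is denoted by $[W]$. It is a vector space over the algebraically closed field $\KK=[\CC]$. The functor $W\mapsto[W]$ is exact, and $[W]=0$ if and only if $W=0$. The roots of $X$ are elements of $\KK$. An element of $\KK$ represented by integers is called a {\it weight}.

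Let $\cD$ be the class of those $E\in D^b(X)$ which are represented by bounded complexes of vector bundles in degrees $\ge-b$, for some constant $b$. It is closed under constant shifts, cones, direct summands and tensor products. The number of factors in a tensor product is always constant.

\begin{definition}
A {\it coefficient system} $\cM$ consists of objects $\cM^p\in D^b(X)$, $p\ge0$, and maps $\Omega^a\otimes\cM^p\to\cM^{a+p}$ which make $\bigoplus\cM^p$ a module over the exterior algebra $\bigoplus\Omega^a$. We require for all constants $p,q$:
\begin{itemize}
\item[(i)] $\cM^p$ has no cohomology sheaves in degrees $<-p$,
\item[(ii)] $H^q(X,\cM^p(w))=0$ for all $w<0$.
\end{itemize}
For $E\in\cD$ and a constant $j$, the {\it stable cohomology} of $E$ is
$$
\bH^j_\cM(E)=\varinjlim_p\ [H^{j+p}(X,E\otimes\cM^p)],
$$
where $p$ runs through the constants and the transition maps are multiplication by $h$. We put $\bH_\cM(E)=\bigoplus_j\bH^j_\cM(E)$. For the coefficient system $\cM^p=\Omega^p$ we simply write $\bH(E)$.
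\end{definition}

Exact triangles give long exact sequences of stable cohomology. There are associative products $\bH(E)\otimes_\KK\bH_\cM(E')\to\bH_\cM(E\otimes E')$, which are graded commutative if $\cM^p=\Omega^p$. We need one further coefficient system.

\begin{example}\label{dubois}
Let $Z\subset X$ be an integral subvariety whose dimension $\delta$ tends to infinity. Let $\underline\Omega^p_Z$ be the $p$-th Du Bois complex, that is, the derived direct image of the $p$-forms on a hyperresolution of $Z$. The theorem of Guill\'en, Navarro Aznar, Puerta and Steenbrink \cite[Theorem 7.29]{PS} says that, for $p+q>\delta$, the sheaf $\mathcal H^q(\underline\Omega^p_Z)$ vanishes, and so does $H^q(Z,\underline\Omega^p_Z(w))$ for $w>0$. The sum of the $\underline\Omega^p_Z$ is a module over $\bigoplus\Omega^a$. Hence so is the sum of the duals
$$
\cM^p=R\mathcal{H}om_X(\underline\Omega_Z^{\delta-p},\omega_X)[d-\delta].
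$$
By Serre duality, $H^q(\cM^p(w))$ is dual to $H^{\delta-q}(\underline\Omega_Z^{\delta-p}(-w))$. Thus it vanishes for all $w$ if $q<-p$, and for all $w<0$ if $p+q<\delta$. Therefore $\cM$ is a coefficient system. By Grothendieck duality each $\cM^p$ is the direct image of a complex on $Z$.

Integration over a resolution of $Z$ is a linear form on $H^\delta(\underline\Omega^\delta_Z)$, so it defines a class $z\in H^0(\cM^0)$. The value of $h^pz$ on $h^{\delta-p}$ is $\deg Z\neq0$. Hence $z\ne0$ in $\bH^0_\cM(\cO_X)$.
\end{example}

The class $-\operatorname{at}_E$ induces an endomorphism $\theta_E$ of $\bH^j_\cM(E\otimes E')$. These endomorphisms are natural, those belonging to different factors commute, and $\theta_{E_1\otimes E_2}=\theta_{E_1}+\theta_{E_2}$.

\begin{definition}
Let $E\in\cD$.
\begin{itemize}
\item[(i)] $E$ is {\it tame} if some non-zero polynomial over $\KK$ annihilates $\theta_E$ on $\bH_\cM(E\otimes E')$ for all $E'\in\cD$ and all $\cM$.
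\item[(ii)] $E$ is {\it pure of weight $a$} if $E\cong W\otimes\cO_X(-a)$ for a graded vector space $W$.
\item[(iii)] $E$ is {\it $u$-heavy} if it is represented by a bounded complex of sums of line bundles $\cO_X(-a)$ which starts in a constant degree, and in which only weights $a>u$ occur in each constant degree.
\end{itemize}
\end{definition}

Tameness is preserved by shifts, cones, direct summands and tensor products. If $E$ is pure of weight $a$, then $\theta_E=a$. Lemma \ref{CH}(b) gives $\prod_i(\theta_{N^*}-\alpha_i)=0$. Hence pure objects, the bundles $\Lambda^iN^*$ and the complex $\cG$ are tame.

Let $E_1,\ldots,E_l$ be tame, let $\beta\in\KK^l$, and put $w=\sum\beta_i$. If $w$ is a weight, we denote by
$$
\bH_\cM(E_1,\ldots,E_l;\beta)\subset\bH_\cM(E_1\otimes\cdots\otimes E_l\otimes\cO_X(w))
$$
the subspace on which all $\theta_{E_i}-\beta_i$ are nilpotent. If $w$ is not a weight, we define this space to be zero. Passing to generalized eigenspaces is exact. Thus we have long exact sequences in each variable $E_i$.

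\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] If $E$ is a vector bundle, then $\theta_E=w$ on $\bH(E(w))$.
\item[(b)] $\bH^j(W\otimes\cO_X)=[W^j]$ for every pure object $W\otimes\cO_X$ of weight $0$. For any direct sum of line bundles $E=\bigoplus_aW_a\otimes\cO_X(-a)$ we have $\bH(E(w))=[W_w]$, in degree $0$.
\item[(c)] If $E$ is $u$-heavy and $w\le u$, then $\bH_\cM(E(w))=0$.
\item[(d)] Suppose that each $E_i$ is either pure, or tame and $t$-heavy, and that $\re\beta_i\le t$ for all $i$. If some $E_i$ is of the second kind, or is pure of a weight different from $\beta_i$, then $\bH_\cM(E_1,\ldots,E_l;\beta)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Claim (a) is Lemma \ref{CH}(a) for $E(w)$. Claim (b) follows from Barth's theorem and the fact that $h$ annihilates $H^q(\Omega^p(a))$ for $a\ne0$.

For (c), fix constants $j$ and $p$. The group $H^{j+p}(E(w)\otimes\cM^p)$ is built from the groups $H^{j+p-i}(E^i(w)\otimes\cM^p)$, where $E^i$ are the terms of the complex. By condition (i) only a constant range of indices $i$ matters. For these the groups vanish by condition (ii).

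In (d) we may assume that every pure factor $E_i$ has weight $\beta_i$. Suppose there are $m\ge1$ heavy factors. Their tensor product is $mt$-heavy, and it remains so after tensoring with the graded vector spaces of the pure factors. The twist which is left over is the sum of the $\beta_i$ belonging to the heavy factors. It is at most $mt$, so (c) applies.
\end{proof}

We can now bound the part of $G$ which has small weight. Let $G_{\le t}\subset G$ be spanned by the generators of weight at most $t$. It is a subcomplex, and it agrees with $G$ in all weights $\le t$.

\begin{proposition}\label{finite}
There are a constant $b\ge0$ and a decomposition of complexes $G_{\le t}=F\oplus F'$ such that $F$ has constant total rank and lives in degrees $\le b$, while $F'$ lives in degrees $>b$ and vanishes in every constant degree. In particular, $\cG$ is obtained by finitely many shifts and cones from line bundles and one tame $t$-heavy object.
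\end{proposition}

\begin{proof}
Put $D=d-2^c-1$, and let $G'$ be the part of $G_{\le t}$ in degrees $>\min\{D,\rho(X)-t-1\}$. This bound tends to infinity. Consider the filtration
$$
0\subset G'\subset G_{\le t}\subset G.
$$
By Proposition \ref{sums}, the generators of $G_{\le t}/G'$ have at most $2^c$ different weights. We refine the filtration according to these weights, sheafify, and restrict to $X$. In view of \eqref{left} we obtain a filtration of $\cG$ in $\cD$ of constant length. Since $G$ is minimal, its middle quotients are pure objects $W_w\otimes\cO_X(-w)$, where $W_w^j=T^j_w$ for constant $j$. The first and the last quotient are $t$-heavy. The first one is tame because its tensor product with any object of $\cD$ has no stable cohomology. The last one is then tame because $\cG$ is.

Fix one of the weights $w$ and put $l=s^2$. By Lemma \ref{basic}(d), among the $l$-fold products of quotients only $(W_w\otimes\cO_X(-w))^{\otimes l}$ contributes to the eigenspace for $(w,\ldots,w)$. Hence the inclusion and the projection which define this subquotient induce isomorphisms
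$$
\bH^j(\cG,\ldots,\cG;w,\ldots,w)\cong[(W_w^{\otimes l})^j].
$$
They commute with permutations of the factors. The idempotent $\varepsilon$ annihilates the left-hand side. By \eqref{schur}, $W_w$ does not contain $s$ independent homogeneous elements whose degrees are constant and of the same parity.

Thus $G_{\le t}$ has at most $4^c$ generators in any constant range of degrees. So there is a constant $b\ge0$ such that $G_{\le t}$ vanishes in all constant degrees $>b$. We take for $F$ and $F'$ its parts in degrees $\le b$ and $>b$. The last claim follows since $G/F$ restricts to a $t$-heavy object.
\end{proof}

\section{A K\"unneth formula for the conormal bundle}

We keep the setting \eqref{setting}. Proposition \ref{finite} describes the complex $\cG$, whereas we need information on its cohomology sheaf $N^*$. The positivity of the roots allows us to pass from one to the other.

\begin{theorem}\label{kunneth}
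Suppose that each of $E_1,\ldots,E_l$ is $\cG$, $N^*$ or a line bundle, and that $\re\beta_i\le t$ for all $i$. Then for every coefficient system $\cM$ the product map
$$
\bH(E_1;\beta_1)\otimes\cdots\otimes\bH(E_l;\beta_l)\otimes\bH_\cM(\cO_X)\longrightarrow\bH_\cM(E_1,\ldots,E_l;\beta)
$$
is bijective. The same holds if the $E_i$ are obtained from these objects by finitely many shifts and cones.
\end{theorem}

Note that the hypothesis bounds each $\beta_i$ but not their sum.

\begin{proof}
Both sides have long exact sequences in each variable. If $\beta$ and all factors but one are fixed, the tame objects for which the map is bijective therefore form a class closed under shifts, cones and direct summands. In particular, the last claim follows from the first.

Suppose first that no factor is $N^*$. By Proposition \ref{finite} we may assume that each factor is a line bundle, or is tame and $t$-heavy. By Lemma \ref{basic}(d), both sides vanish unless $E_i=\cO_X(-\beta_i)$ for all $i$. In that case the map is bijective because $\bH(\cO_X)=\KK$.

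In general we may assume that $\beta_i$ is a root whenever $E_i=N^*$, since otherwise both sides vanish. For a root $\alpha$ let $\ell(\alpha)$ be the number of roots whose real part is at most $\re\alpha$. We use induction on
$$
\sum_{i\,:\,E_i=N^*}(c+1)^{\ell(\beta_i)},
$$
for all $l$ and $\cM$ simultaneously. Say $E_1=N^*$. The canonical filtration of $\cG$ shows that $N^*$ is obtained by shifts and cones from $\cG$, $\cO_X$ and the bundles $\Lambda^jN^*$ with $2\le j\le c$. Replacing $E_1$ by $\cG$ or $\cO_X$ lowers the sum. Since $\Lambda^jN^*$ is a direct summand of $(N^*)^{\otimes j}$, it remains to treat $E_1=(N^*)^{\otimes j}$ for $2\le j\le c$.

In this case the right-hand side is
$$
\bigoplus_\gamma\bH_\cM(N^*,\ldots,N^*,E_2,\ldots,E_l;\gamma_1,\ldots,\gamma_j,\beta_2,\ldots,\beta_l),
$$
where $\gamma$ runs through the $j$-tuples of roots with sum $\beta_1$. In the same way $\bH(E_1;\beta_1)=\bigoplus_\gamma\bH(N^*,\ldots,N^*;\gamma)$. Lemma \ref{positive} gives $\re\gamma_i<\re\beta_1$, hence $\ell(\gamma_i)<\ell(\beta_1)$. As $j\le c$, the induction hypothesis applies to all these summands. It identifies both sides with
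$$
\bigoplus_\gamma\ \bigotimes_{i=1}^j\bH(N^*;\gamma_i)\otimes\bigotimes_{i=2}^l\bH(E_i;\beta_i)\otimes\bH_\cM(\cO_X).
$$
The claim follows by the associativity of the product.
\end{proof}

\begin{definition}
A sequence of forms $f_1,\ldots,f_r\in I(X)$ of degrees $a_1,\ldots,a_r\le t$ is {\it admissible} if their differentials are linearly independent at every point of $X$. The empty sequence is allowed.
\end{definition}

Let $V$ be the subscheme defined by an admissible sequence. Every component of $V$ has codimension at most $r\le c\le d$, so it meets $X$. Along $X$ the scheme $V$ is smooth of codimension $r$. Hence $V$ is an integral complete intersection. Let $N_V$ be the normal bundle of $X$ in $V$. There is an exact sequence of bundles
$$
0\to\bigoplus_i\cO_X(-a_i)\to N^*\to N_V^*\to0.
$$
Thus Theorem \ref{kunneth} applies to $N_V^*$, and the Chern polynomial of $N_V$ divides that of $N$. In particular, the eigenvalues of $\theta_{N_V^*}$ are roots of $X$. We put
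$$
U_w=\bH(N_V^*(w))\qquad\text{and}\qquad U=\bigoplus_{w\le t}U_w .
$$
By Lemma \ref{basic}(a) we have $U_w=\bH(N_V^*;w)$. Hence only finitely many weights occur in $U$, and they are positive.

\begin{corollary}\label{conormal}
\begin{itemize}
\item[(a)] If $w\le t$, then $\bH((\Lambda^iN_V^*)(w))\cong(\Lambda^iU)_w$, where the exterior power is taken in the graded sense. If all roots have real part at most $t$, this holds for every weight $w$.
\item[(b)] $U$ is concentrated in even degrees.
\item[(c)] If $w\le t$ and $\sigma\in H^0(N_V^*(w))$ has a non-zero class in $U^0_w$, then $\sigma$ vanishes nowhere.
\end{itemize}
\end{corollary}

\begin{proof}
(a) By Lemma \ref{basic}(a), the space $\bH((N_V^*)^{\otimes i}(w))$ is the sum of the eigenspaces for the $i$-tuples of roots with sum $w$. Under either hypothesis these roots have real part at most $t$. Theorem \ref{kunneth} identifies the space with $(U^{\otimes i})_w$, compatibly with permutations. Now take antisymmetric parts.

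(b) Suppose that $0\ne x\in U_w$ has odd degree. By Theorem \ref{kunneth}, the power $x^{c+1}$ is non-zero in $\bH((N_V^*(w))^{\otimes(c+1)})$. By graded commutativity, permutations act on it through their sign. So it lies in the stable cohomology of $\Lambda^{c+1}(N_V^*(w))=0$, which is absurd.

(c) Suppose that $Z$ is an irreducible component of the zero set of $\sigma$. Then $\dim Z\ge d-c$. Let $\cM$ and $z$ be as in Example \ref{dubois}. The product $\sigma z$ is zero, because $\cM^0$ comes from $Z$ and $\sigma|_Z=0$. Since both factors are non-zero, this contradicts Theorem \ref{kunneth}.
\end{proof}

\section{Higher normality}

In this section we compare $U$ with a free resolution over the coordinate ring of $V$. This leads to a slightly stronger form of Theorem \ref{main}.

\begin{proposition}\label{maximal}
In the setting \eqref{setting}, let $f_1,\ldots,f_r$ be an admissible sequence of maximal length, and put $A=R/(f_1,\ldots,f_r)$. Then $U$ is concentrated in degrees $\ge2$, and the map $A_w\to H^0(\cO_X(w))$ is bijective for all $w\le t$.
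\end{proposition}

\begin{proof}
Let $b$, $F$ and $F'$ be as in Proposition \ref{finite}. Let $L$ be the minimal free resolution of $\tau_{\le b}B$ over $A$, and write $L^j=\bigoplus_wS^j_w\otimes A(-w)$. Then $L^j=0$ for $j>b$. By the theorems of Kodaira and Barth, $L$ has only one generator of weight $\le0$. It has degree and weight $0$ and represents $1\in H^0(\cO_X)$. Let $u$ be the smallest weight $w>0$ with $S^j_w\ne0$ for some $j\le0$, if there is such a weight $w\le t$. Otherwise put $u=t$. Let $Q\subset L$ be the subcomplex spanned by the generators of weight at most $u$.

A generator of $Q$ of degree $j\le-2$ would have weight $u$. Its differential would lie in $(\fm L^{j+1})_u=0$. By minimality it would give a non-zero class in $H^j(B)=0$. Hence $Q$ lives in degrees $-1,\ldots,b$.

Let $\kappa\colon X\to V$ be the inclusion, and put $\cG_V=\kappa^*\kappa_*\cO_X$. Since $V$ is smooth along $X$, the cohomology sheaf of $\cG_V$ in degree $-i$ is $\Lambda^iN_V^*$. We proceed in three steps.

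\smallskip\noindent
(I) Let $M$ be the cone of $Q\to B$. We claim that $\iota^*\widetilde M$ is $u$-heavy, where $\widetilde M$ is regarded as a complex on $\PP$.

It suffices to examine $M\otimes^L_R\CC$, whose cohomology gives the generators of the minimal free resolution of $M$ over $R$. It lives in degrees $\ge-c-2$, by \eqref{left} and because $A$ has projective dimension $r\le c$. There is an exact triangle $L/Q\to M\to\tau_{>b}B$. The complex $L/Q$ is zero in weights $\le u$. The map $F'\to\tau_{>b}B$ is a quasi-isomorphism in weights $\le t$. Hence $M\otimes_R^L\CC$ and $F'\otimes_R\CC$ have the same cohomology in weights $\le u$. The latter vanishes in every constant degree, which proves the claim.

\smallskip\noindent
(II) We show that the map $Q\to B$ induces isomorphisms
\begin{equation}\label{compare}
[S^j_w]\cong\bH^j(\cG_V(w))\quad\text{for all }w\le u\text{ and all constants }j.
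\end{equation}

The complex $Q$ is minimal and of constant length. So Lemma \ref{basic}(b) gives $\bH^j(\kappa^*\widetilde Q(w))=[S^j_w]$ for $w\le u$. Put $E=\kappa^*\widetilde M$. This is the cone of $\kappa^*\widetilde Q\to\cG_V$, so we have to prove that $\bH(E(w))=0$ for $w\le u$.

The cohomology of the complex of bimodules $A\otimes_R^LA$ is the exterior algebra over $A$ on $\bigoplus A(-a_i)$. Its canonical filtration therefore yields an exact triangle
$$
E'\to\iota^*\widetilde M\to E,
$$
in which $E'$ is an iterated extension of the objects $E(-a_I)[\,|I|\,]$. Here $I$ runs through the non-empty subsets of $\{1,\ldots,r\}$, and $a_I=\sum_{i\in I}a_i$. By step (I) and Lemma \ref{basic}(c), we have $\bH^j(E(w))\cong\bH^{j+1}(E'(w))$ for $w\le u$. Thus, if $\bH^j(E(w))\ne0$, then
$$
\bH^{j+1+|I|}(E(w-a_I))\ne0\quad\text{for some }I\ne\emptyset.
$$
Repeating this, we get an infinite sequence of non-zero groups with strictly increasing degrees and strictly decreasing weights. But $\bH^j(E(w))\cong\bH^j(\cG_V(w))$ for $j>b$ and $w\le u$. By Lemma \ref{basic}(a), applied to the tame bundles $\Lambda^iN_V^*$, the space $\bH(\cG_V(w))$ is non-zero for only finitely many $w$. This contradiction proves \eqref{compare}.

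\smallskip\noindent
(III) Let $0<w\le u$, and assume that $U_{w'}$ is concentrated in degrees $\ge2$ for all $w'<w$. For $i\ge2$ the space $(\Lambda^iU)_w$ involves only weights smaller than $w$, so it lives in degrees $\ge2i$. By Corollary \ref{conormal}(a), the piece $\Lambda^iN_V^*[i]$ of $\cG_V$ contributes to $\bH(\cG_V(w))$ only in degrees $\ge i\ge2$. The piece $\cO_X$ does not contribute, as $w\ne0$. Hence \eqref{compare} gives
\begin{equation}\label{generators}
[S^j_w]\cong U_w^{j+1}\quad\text{for }j\le0.
\end{equation}
For $j\le-2$ the left-hand side is zero. For $j=0$ the right-hand side is zero by Corollary \ref{conormal}(b).

Suppose that $S^{-1}_w$ contains an element $y\ne0$. Then $w=u$, and the differential of $y$ is $f\cdot1$ with $f\in A_u$. The form $f$ vanishes on $X$, and $f\ne0$ because $H^{-1}(B)=0$. The elements $y$ and $1$ span a subcomplex of $Q$ isomorphic to the Koszul complex on $f$, which maps to $\cO_X$ by the augmentation. After applying $\kappa^*$, the induced map on cohomology sheaves in degree $-1$ is, up to sign, the differential $df\colon\cO_X(-u)\to N_V^*$. Thus \eqref{generators} maps $y$ to the class of $\pm df$, which is therefore non-zero. By Corollary \ref{conormal}(c), the section $df$ vanishes nowhere. So a lift of $f$ to $R$ extends our admissible sequence, contrary to its maximality.

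We have shown that both sides of \eqref{generators} vanish for all $j\le0$. Since only finitely many weights occur in $U$, it follows by induction that $U_w$ is concentrated in degrees $\ge2$ for all $w\le u$. The argument then applies to $w=u$ and gives $S^{-1}_u=S^0_u=0$. By the definition of $u$, this means that $u=t$ and that $1$ is the only generator of $L$ of degree $\le0$ and weight $\le t$. Hence $H^0(\cO_X(w))=H^0(L)_w=A_w$ for all $w\le t$.
\end{proof}

We now return to individual varieties.

\begin{theorem}\label{general}
For every $c$ there is a constant $C_0$ with the following property. If $X$ is smooth of codimension $c$ and dimension $d\ge C_0$, and $1\le t\le\rho(X)-C_0$, then there is an admissible sequence $f_1,\ldots,f_r$ such that
$$
(R/(f_1,\ldots,f_r))_w\longrightarrow H^0(\cO_X(w))
$$
is bijective for all $w\le t$.
\end{theorem}

\begin{proof}
Otherwise there is, for every large $\nu$, a counterexample $(X_\nu,t_\nu)$ to the statement with $C_0=\nu$. This sequence satisfies \eqref{setting}. By Proposition \ref{maximal} the conclusion holds for almost all $\nu$, a contradiction.
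\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C\ge C_0+2^c+1$. By \eqref{rho} we may apply Theorem \ref{general} with $t=k$. Surjectivity gives (a). Injectivity says that $I(X)$ and $(f_1,\ldots,f_r)$ agree in all weights $\le k$, which gives (b).
\end{proof}

\begin{remark}
Suppose that a smooth variety has a weak $\Omega$-resolution in the sense of \cite{Na}. A summand $\Omega^1_\PP(-e)$ of its first term contributes to $H^1(\cJ_X(e))$. Thus every such twist satisfies $e>d-C$.
\end{remark}

\section{Complete intersections}

It remains to prove Theorem \ref{ci}. Two of its parts reduce to the following consequence of Theorem \ref{general}.

\begin{lemma}\label{depth}
If $d\ge C_0$ and $H^a_*(\cO_X)=0$ for $1\le a\le2^c+1$, then $X$ is a complete intersection.
\end{lemma}

\begin{proof}
The canonical bundle of $X$ is a power of $\cO_X(1)$. Hence Serre duality gives $\rho(X)=\infty$. Now apply Theorem \ref{general} with a number $t$ which exceeds the degrees of the generators of $I(X)$.
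\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
(a) By Theorem \ref{general}, the forms of degree at most $d-C$ in $I(X)$ define an integral complete intersection $V$. It contains $X$ and lies in the given zero set. Thus $V=X$.

For each of the other parts, suppose that no constant works. Then there is a sequence of varieties $X_\nu$ which satisfy the hypotheses with $C=\nu$ and are not complete intersections. We use the conventions of Section \ref{stable}.

(b) Put $t=d-\nu$. It is positive by Lemma \ref{positive}, and \eqref{setting} holds by \eqref{rho}. Let $V$ be defined by an admissible sequence of maximal length. Let $m$ be the rank of $N_V$, and write $\Lambda^mN_V\cong\cO_X(w)$. Corollary \ref{conormal}(a) shows that $(\Lambda^mU)_w\cong\bH(\cO_X)=\KK$, in degree $0$. By Proposition \ref{maximal}, the space $\Lambda^mU$ lives in degrees $\ge2m$. Hence $m=0$ and $X=V$, a contradiction.

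(c) Put $t=\max\{e+1,1\}$. Again \eqref{setting} holds. Kodaira's theorem gives
\begin{equation}\label{kodaira}
H^a(\cO_X(w))=0\quad\text{for }a\ge1\text{ and }w\ge t.
\end{equation}
Let $F$ be as in Proposition \ref{finite}, and let $a$ be maximal with $F^a\ne0$. The module $H^a(F)$ is the cokernel of a matrix of constant size with entries in $\fm$. Since $n$ tends to infinity, Krull's theorem shows that it is not of finite length. It is generated in weights $\le t$, so
$$
H^a(\cO_X(t))=H^a(F)_t\ne0.
$$
Thus $a\le0$ by \eqref{kodaira}. It follows that $G_{\le t}$ vanishes in every positive constant degree $j$, and so $H^j(\cO_X(w))=0$ for $w\le t$. Together with \eqref{kodaira} this shows that Lemma \ref{depth} applies, a contradiction.

(d) Here we may take $t=1$. By Lemma \ref{depth} there are a constant $p$ with $2\le p\le2^c+2$ and a weight $e$ such that $H^p(\cJ_X(e))\ne0$. According to \cite[Corollary 5.4]{Na}, the sheaf $\cJ_X$ has two resolutions of the form
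$$
0\to\mathcal E_c\to\cdots\to\mathcal E_1\to\cJ_X\to0 .
$$
In the first one $\mathcal E_1$, and in the second one $\mathcal E_c$, is a direct sum of line bundles and twists of bundles $\Omega^q_\PP$. All other terms are sums of line bundles. The first resolution gives $H^p_*(\mathcal E_1)\cong H^p_*(\cJ_X)$, and the second one gives $H^p_*(\cJ_X)\cong H^{p+c-1}_*(\mathcal E_c)$. Choosing suitable summands, we obtain morphisms in $D^b(\PP)$
\begin{equation}\label{factor}
\Omega^p_\PP[p]\longrightarrow\cJ_X(e)[p]\longrightarrow\Omega_\PP^{p+c-1}[p+c-1]
\end{equation}
whose composition is non-zero.

The bundle $\Omega^p_\PP$ is simple, and $\operatorname{Ext}^i(\Omega^p_\PP,\cO_\PP(w))=0$ for $0<i<n-p$ and all $w$. The Koszul complex therefore shows that the morphisms between the outer terms of \eqref{factor} form a space of dimension one. Thus we may assume that the composition is induced by the inclusion $K_{\le p}\subset K_{\le p+c-1}$ of truncated Koszul complexes.

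Restrict \eqref{factor} to $X$, where all three terms are tame. Take the tensor power with $l=s^2$ factors, and pass to the eigenspaces for $(1,\ldots,1)$. In both Koszul complexes the only term of weight one is $R_1\otimes\cO_X(-1)[1]$. Hence we get a factorization of the identity of $[(R_1[1])^{\otimes l}]$ through a subspace of the stable cohomology of $(\iota^*\cJ_X(e+1)[p])^{\otimes l}$. It commutes with permutations, and $\varepsilon$ annihilates the middle space. So $\varepsilon$ annihilates $(R_1[1])^{\otimes l}$, and \eqref{schur} gives $n+1<s$. This is impossible since $n$ tends to infinity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} A.~Alzati, G.~Ottaviani, {\it A linear bound on the $t$-normality of codimension two subvarieties of $\PP^n$}, J.\ Reine Angew.\ Math.\ {\bf 409} (1990), 35--40.

\bibitem{At} M.~F.~Atiyah, {\it Complex analytic connections in fibre bundles}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 85} (1957), 181--207.

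\bibitem{BEL} A.~Bertram, L.~Ein, R.~Lazarsfeld, {\it Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J.\ Amer.\ Math.\ Soc.\ {\bf 4} (1991), 587--602.

\bibitem{Br} C.~Brandigi, {\it On quadratic and higher normality of small codimension projective varieties}, arXiv:math/0002140.

\bibitem{Ch} M.-C.~Chang, {\it Characterization of arithmetically Buchsbaum subschemes of codimension $2$ in $\PP^n$}, J.\ Differential Geom.\ {\bf 31} (1990), 323--341.

\bibitem{De} P.~Deligne, {\it Cat\'egories tensorielles}, Mosc.\ Math.\ J.\ {\bf 2} (2002), 227--248.

\bibitem{DM} P.~De Poi, E.~Mezzetti, {\it Congruences of lines in $\PP^5$, quadratic normality, and completely exceptional Monge-Amp\`ere equations}, arXiv:0710.5110.

\bibitem{ESS} D.~Erman, S.~V~Sam, A.~Snowden, {\it Strength and Hartshorne's conjecture in high degree}, arXiv:1804.09730.

\bibitem{Fe} T.~Fedorov, {\it On projective varieties of degree less than their dimension}, arXiv:2612.15357.

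\bibitem{FL} W.~Fulton, R.~Lazarsfeld, {\it Positive polynomials for ample vector bundles}, Ann.\ of Math.\ {\bf 118} (1983), 35--60.

\bibitem{Ha} R.~Hartshorne, {\it Varieties of small codimension in projective space}, Bull.\ Amer.\ Math.\ Soc.\ {\bf 80} (1974), 1017--1032.

\bibitem{HS} A.~Holme, M.~Schneider, {\it A computer aided approach to codimension $2$ subvarieties of $\PP_n$, $n\ge6$}, J.\ Reine Angew.\ Math.\ {\bf 357} (1985), 205--220.

\bibitem{HL} D.~Huybrechts, M.~Lehn, {\it The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{La} R.~Lazarsfeld, {\it Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Na} U.~Nagel, {\it Characterization of some projective subschemes by locally free resolutions}, arXiv preprint, December 2002.

\bibitem{PLS} T.~Peternell, J.~Le Potier, M.~Schneider, {\it Vanishing theorems, linear and quadratic normality}, Invent.\ Math.\ {\bf 87} (1987), 573--586.

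\bibitem{PS} C.~Peters, J.~Steenbrink, {\it Mixed Hodge structures}, Springer, 2008.

\bibitem{Ra} Z.~Ran, {\it On projective varieties of codimension $2$}, Invent.\ Math.\ {\bf 73} (1983), 333--336.

\bibitem{Za} F.~L.~Zak, {\it Tangents and secants of algebraic varieties}, Transl.\ Math.\ Monogr.\ {\bf 127}, Amer.\ Math.\ Soc., 1993.

\end{thebibliography}

\end{document}
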